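\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\bN{\mathbb{N}}
\def\bE{\mathbb{E}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\fa{\mathfrak{a}}
\def\fe{\mathfrak{e}}
\def\al{\alpha}
\def\ba{\bar\alpha}
\def\bc{\bar\chi}
\def\la{\langle}
\def\ra{\rangle}
\def\one{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{An asymptotic expansion to all orders for the ground state energy of a dilute hard-sphere gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

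\begin{document}
\maketitle

\begin{abstract}
We consider a three-dimensional gas of bosonic hard spheres with scattering length $\fa$, in the thermodynamic limit at density $\rho$. We prove that its ground state energy density has a complete asymptotic expansion as $\rho\fa^3\to0$, in powers of $(\rho\fa^3)^{1/2}$ multiplied by polynomials in $\log\rho\fa^3$. The Lee-Huang-Yang formula gives its first two terms. The proof shows that low-energy states are locally close to a uniform condensate, removes the hard core through a short-time expansion in Brownian collisions, and solves the resulting equations for the ground state correlations in density and phase variables.
\end{abstract}

\section{Introduction and main result}

According to Lee-Huang-Yang \cite{LHY}, Wu \cite{Wu}, Hugenholtz-Pines \cite{HP} and Sawada \cite{Sa}, the ground state energy per unit volume of a dilute Bose gas with density $\rho$ and scattering length $\fa$ should be
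\begin{equation}\label{eq:LHY}
e(\rho)=4\pi\fa\rho^2\Big[1+\frac{128}{15\sqrt\pi}(\rho\fa^3)^{1/2}+8\Big(\frac{4\pi}3-\sqrt3\Big)\rho\fa^3\log(\rho\fa^3)+\dots\Big].
\end{equation}
Formal perturbation theory suggests that this is the beginning of an infinite series, built from powers of $(\rho\fa^3)^{1/2}$ and of $\log\rho\fa^3$, whose coefficients are determined by few-body scattering; see \cite{BN,BHH}.

So far, \eqref{eq:LHY} has been justified one term at a time. The leading order is due to Dyson \cite{Dy} and Lieb-Yngvason \cite{LY}. The second term was obtained as an upper bound for integrable potentials in \cite{YY,BCS}, and as a lower bound in \cite{FS1,FS2}, the latter paper allowing hard cores. For hard spheres, Basti, Cenatiempo, Olgiati, Pasqualetti and Schlein \cite{BCOPS} proved a second order upper bound in the Gross-Pitaevskii regime. In the thermodynamic limit, after the bound of the correct order in \cite{BCGOPS}, the sharp constant was recently reached in \cite{BBCOS,BBCOS2}. For integrable potentials, the third term was derived in the Gross-Pitaevskii regime in \cite{COSS}, and as an upper bound in the thermodynamic limit in \cite{BOSS}. Expansions to arbitrary order are known for mean-field interactions in a fixed volume \cite{BPS}, where there is a spectral gap and no short-distance singularity.

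The goal of this paper is to show that the whole series exists, for hard spheres and in the thermodynamic limit.

We consider $N$ bosons on the three-dimensional torus $\Lambda$ with side length $L$. Let $H_N$ be the operator $\sum_{j=1}^N-\Delta_{x_j}$, acting on symmetric functions, with Dirichlet conditions on the set where $|x_i-x_j|\le\fa$ for some $i\neq j$. Let $E_N$ be its lowest eigenvalue. The limit
\begin{equation}\label{eq:e}
e(\rho)=\lim_{N,L\to\infty,\; N/L^3\to\rho}E_N/L^3
\end{equation}
exists for small $\rho$ and is a convex function of $\rho$; see \cite{Ru}.

\begin{theorem}\label{thm:main}
There exist real polynomials $Q_0,Q_1,Q_2,\dots$ such that, for every $n\in\bN$,
\begin{equation}\label{eq:main}
e(\rho)=4\pi\fa\rho^2\Big[\sum_{j=0}^nQ_j(\log\rho\fa^3)\,(\rho\fa^3)^{j/2}+o\big((\rho\fa^3)^{n/2}\big)\Big]
\end{equation}
as $\rho\fa^3\to0$.
\end{theorem}

{\it Remarks.}

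\medskip

1) Comparison with \cite{FS2,BBCOS} gives $Q_0=1$ and $Q_1=128/(15\sqrt\pi)$. Hence the Lee-Huang-Yang formula holds, from above and from below, with a relative error $O(\rho\fa^3|\log\rho\fa^3|^C)$. Up to the power of the logarithm, this is the error predicted by \eqref{eq:LHY}. To any given precision, our proof expresses the energy through collision probabilities of a bounded number of Brownian paths. We do not evaluate the polynomials $Q_j$ for $j\ge2$, and we do not determine their degrees.

\medskip

2) The expansion can be differentiated term by term. Indeed, by convexity, the one-sided derivatives of $e$ lie between its difference quotients with steps $\pm\rho(\rho\fa^3)^A$, and \eqref{eq:main} controls these quotients for every $A$. Thus the chemical potential has a complete expansion as well.

\medskip

3) The proof does not rely on the energy asymptotics recalled above. Nor does it use Bose-Einstein condensation in the thermodynamic limit, which is the subject of the recent preprint \cite{OAI}.

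\bigskip

As in \cite{BCOPS}, we treat separately the correlations below and above an intermediate length scale. In contrast to \cite{BCOPS}, we do not compute the energy of a trial state. We derive instead approximate equations for correlation functions in the true ground state, and we solve them by iteration. Upper and lower bounds are then obtained together. There are three difficulties.

First, the iteration can only start if we know that the gas is locally close to a uniform condensate, up to a probability smaller than any power of $\rho\fa^3$. Bounds on the energy density do not give this. We use the fact that the bosonic ground state energy is also a lower bound when one particle is made distinguishable. This means that $-\Delta+8\pi\fa\varrho(x)-\mu$ is almost non-negative, where $\varrho$ is the fluctuating density and $\mu$ is the chemical potential. Testing this inequality with a difference of two translates of the wave function shows that $\varrho$ is almost constant. The argument resembles the use of derivatives of a stable solution as test functions in elliptic theory \cite{SZ}.

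Second, the hard core has to be removed to all orders. We use Ursell's expansion in its path integral form \cite{LeeY,Gi}, for a time step much shorter than $(\rho\fa)^{-1}$. We then show that collision probabilities of Brownian spheres have expansions in powers of the diameter and of its logarithm. This is the origin of the logarithms in \eqref{eq:main}.

Third, there is no spectral gap. We pass to density and phase variables, as in Popov's approach \cite{Po}, so that each step of the iteration loses only a logarithm of the volume. Expansions obtained from integration by parts and a priori bounds go back to work on classical lattice systems with a continuous symmetry \cite{BFLLS}. For the Bose gas, the infrared problem was studied order by order in \cite{Be}, and functional integrals with a finite time step were developed in \cite{BFKT}.

The paper is organised as follows. Sect.~\ref{sec:apriori} contains elementary a priori bounds, and Sect.~\ref{sec:coll} the facts we need on Brownian collisions. In Sect.~\ref{sec:rigid} we prove that low-energy states are locally uniform. In Sect.~\ref{sec:corr} we turn this into bounds on correlation functions. We derive an effective lattice action in Sect.~\ref{sec:lattice} and invert its linearized equations in Sect.~\ref{sec:polar}. Theorem~\ref{thm:main} is proven in Sect.~\ref{sec:proof}. The expansion of the collision integrals is deferred to Appendix~\ref{app}.

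\section{Scaling and a priori bounds}\label{sec:apriori}

We choose the unit of length so that $8\pi\fa\rho=1$. In these units, we write $\eps^{-1}$ for the density and $a=\eps/8\pi$ for the scattering length. Then $\eps^2=(8\pi)^3\rho\fa^3$, and the energy per particle is
\[
\fe(\eps)=e(\rho)/(8\pi\fa\rho^2).
\]
We have to expand $\fe$ in powers of $\eps$ and $\log\eps$. From now on $\eps$ is small, $L\ge\eps^{-1}$ and $N=\lfloor L^3/\eps\rfloor$. Constants do not depend on $\eps$ or $L$. The letter $\delta$ denotes a positive absolute constant, which may decrease from one statement to the next.

The Dirichlet energy is a convex function of $|\Phi|^2$. Therefore $E_n$ is also the ground state energy without permutation symmetry, and $H_N$ has a normalized, non-negative and translation invariant ground state $\Psi$. We have
\begin{equation}\label{eq:mu}
0\le\mu_n:=E_n-E_{n-1}\le C\qquad\text{for }n\le2N.
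\end{equation}
For the upper bound, multiply a ground state of $n-1$ particles with the function $\min\{1,(\min_{j<n}|x_n-x_j|/a-1)_+\}$. This raises the energy by at most $Cna/(L^3-Cna^3)$.

Let $\cH_n=L^2_s(\Lambda^n)$. On the Fock space $\bigoplus_n\cH_n$, with number operator $\cN$ and $H=\bigoplus_nH_n$, we use the rescaled annihilation operators
\[
(\al_x\Phi)(X)=\sqrt{\eps n}\,\Phi(x,X)\quad(\Phi\in\cH_n),\qquad[\al_x,\al_y^*]=\eps\,\delta(x-y).
\]
For real $g$ we set $\al(g)=\int g(x)\al_x\,dx$ and $\varrho(g)=\eps\sum_jg(x_j)=\int g(x)\al^*_x\al_x\,dx$. On $\cH_n$ we write $K=H_n-E_n\ge0$ and $P_t=e^{-tK}$. Semigroups are extended by zero to configurations violating the hard-core condition. We only use sectors with $n\le2N$.

We begin by expressing the energy through a correlation function in finite volume. Let $h$ be uniformly distributed on $\{1/2\le|h|\le1\}$ and $c_0=6/\bE|h|^2$. The quantity
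\begin{equation}\label{eq:Gamma}
\Gamma_r=\bE\,\la\Psi,\al^*_{x+rh}\al_x\Psi\ra
\end{equation}
does not depend on $x$.

\begin{lemma}\label{lm:energy}
For $0<r\le a^4$ we have
\[
\big|\fe(\eps)-c_0r^{-2}(1-\Gamma_r)\big|\le C\eps^{-2}\big(r^{1/3}+r^{-2}L^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
We first compare two tori with sides $L_1,L_2$ and particle numbers $N_1,N_2$. Let $\ell=\min(L_1,L_2)^{1/2}$. Localize the ground state of the first torus, with a smooth one-particle cutoff $\vartheta$ that is supported in a cube of side $\ell-1$ and equals one on a cube of side $\ell-3$. We get a mixed state with mean particle number $N_1L_1^{-3}\int\vartheta^2$ and energy $L_1^{-3}\int(E_{N_1}\vartheta^2+N_1|\nabla\vartheta|^2)$. Place independent copies of it on a grid of cubes of side $\ell$ in the second torus. Each cube holds at most $C\ell^3a^{-3}$ particles, so the total number differs from $N_2$, on average, by at most $C\eps^{-2}N_2/\ell$. By \eqref{eq:mu}, $E_{N_2}/N_2\le E_{N_1}/N_1+C\eps^{-2}/\ell$. Sending either side length to infinity, we find
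\begin{equation}\label{eq:finite}
|E_N/N-\fe(\eps)|\le C\eps^{-2}L^{-1/2}.
\end{equation}

Let $T(\Phi)=\frac{c_0}{2r^2}\bE\|\Phi(x_1+rh,x_2,\dots)-\Phi\|^2$. Then $T(\Psi)\le\|\nabla_1\Psi\|^2=E_N/N$, and $T(\Psi)=c_0r^{-2}(1-\Gamma_r+O(L^{-3}))$. For a lower bound, let $\beta$ be the square of a smooth bump function supported in $\{|x|\le r^{1/3}\}$, with $\int\beta^2=1$, and set
\[
\Theta(X)=\Big[\int\prod_j\beta^2(x_j-y_j)\,\Psi^2(Y)\,dY\Big]^{1/2}.
\]
The triangle inequality gives $T(\Theta)\le T(\Psi)$. From $|\nabla\beta|^2\le Cr^{-2/3}\|\beta\|_\infty\beta$ and Cauchy-Schwarz we get $\|\nabla_1^2\Theta\|\le Cr^{-2/3}$. Hence $\|\nabla_1\Theta\|^2\le T(\Psi)+Cr^{1/3}$. The normalized function $\Theta$ is a trial state for the scattering length $a-2r^{1/3}$. By scaling, convexity of $e$ and \eqref{eq:mu}, this change of $a$ changes the energy per particle in infinite volume by $O(r^{1/3}/a)$. We conclude with \eqref{eq:finite}.
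\end{proof}

\begin{lemma}\label{lm:local}
If $\cN_B$ is the number of particles in a unit cube $B$, then
\[
(\eps\cN_B)^2+\int_B\nabla\al_x^*\cdot\nabla\al_x\,dx\le C(1+\eps K).
\]
\end{lemma}

\begin{proof}
The energy of $k\ge2$ hard spheres in the doubled cube $2B$ is at least $c\eps k^2$. To see this, divide $2B$ into congruent cubes of side $\ell$, whose number is between $k/16$ and $k/2$. At least $k/2$ particles share their cube with another one. By the Poincar\'e-Sobolev inequality, each of them has Neumann energy at least $ca/\ell^3$.

Now localize every particle with a partition of unity subordinate to $2B$ and $B^c$. If $k$ particles are assigned to $2B$, the others have energy at least $E_n-Ck$, by \eqref{eq:mu}. The IMS formula gives
\[
K\ge\frac1{2\eps}\int_B\nabla\al_x^*\cdot\nabla\al_x\,dx+c\eps\cN_B^2-C\cN_{2B}.
\]
Sum over the integer translates of $B$, with exponentially decaying weights, and complete the square.
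\end{proof}

To control particles at prescribed points we introduce the norms
\[
|\Phi|_m=\max_{0\le k\le m}\ \sup_{x_1,\dots,x_k}\|\al_{x_1}\cdots\al_{x_k}\Phi\|.
\]
They are increasing functions of the pointwise modulus of $\Phi$. Let $p_t$ be the kernel of $e^{t\Delta}$ and $p_t^x=p_t(\cdot-x)$. In the Feynman-Kac formula we can drop the constraints on the path ending at $x$. This gives the inequality between integral kernels
\begin{equation}\label{eq:drop}
0\le\al_xP_t\le e^{t\mu_n}P_t\,\al(p_t^x)\qquad\text{on }\cH_n.
\end{equation}

\begin{lemma}\label{lm:ampl}
For every $m$ there is $C>0$ such that, for all $t>0$,
\begin{gather}
|P_t\Phi|_m\le C|\Phi|_m,\qquad|P_t\Phi|_m\le C(1+t^{-C})\|\Phi\|,\label{eq:ampl1}\\
|\al(g)\Phi|_m+|\al^*(g)\Phi|_m\le C(\|g\|_1+\eps\|g\|_\infty)|\Phi|_{m+1}.\label{eq:ampl2}
\end{gather}
\end{lemma}

\begin{proof}
For $t\le1$, the first bound follows from \eqref{eq:drop}. For the second, use \eqref{eq:drop} to separate the annihilation operators by factors $P_{t/(m+1)}$. By Lemma~\ref{lm:local}, $\|\al(g)P_s\|\le Cs^{-1/2}\sum_B\|g\|_{L^2(B)}$ for $s\le1$, with the sum running over a covering by unit cubes. The case $t=1$ of the second bound implies both bounds for $t>1$. Finally, \eqref{eq:ampl2} follows from the commutation relations.
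\end{proof}

\section{Collisions of Brownian spheres}\label{sec:coll}

We write $d\omega$ for the measure on Brownian paths with generator $\Delta$ and Lebesgue distributed initial point. Two paths \emph{collide} if their distance is at most $a$ at some time. A set of paths is \emph{connected} if its graph of collisions is connected.

\begin{lemma}\label{lm:tree}
Let $a^2\le t\le1$. Consider $n$ paths on $m$ consecutive time intervals of length $t$, with one point of one path fixed. With constants depending on $n$ and $m$:
\begin{itemize}
\item[(i)] For $n=2$ and $m=1$, the colliding pairs have measure $\eps t+O(\eps^2\sqrt t)$.
\item[(ii)] The connected families have measure at most $C(\eps t)^{n-1}$. This remains true with the weight $\exp(d/\sqrt t)$, where $d$ is the diameter of the family.
\item[(iii)] The connected families with collisions in $k\ge2$ different intervals have measure at most $C(a/\sqrt t)^{k/8}$.
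\end{itemize}
\end{lemma}

\begin{proof}
The measure in (i) is the mean volume of the Wiener sausage of the relative motion. In $\bR^3$ this is $8\pi at+8a^2\sqrt{2\pi t}+4\pi a^3/3$ \cite{Sp}; paths that wind around the torus give an exponentially small correction.

For (ii), divide time into cells of length about $a^2$. A collision in a given cell forces the positions of the two paths at the beginning of the cell to be at distance at most $a+\operatorname{osc}\omega+\operatorname{osc}\omega'$, with the oscillations taken over that cell. Hence the translates of $\omega'$ that collide with $\omega$ have Lebesgue measure at most $Cat\,Y(\omega)Y(\omega')$. Here $Y(\omega)$ is the average over the cells of $(1+a^{-1}\operatorname{osc}\omega)^3$, and all its moments are bounded. Integrate out the translations along a spanning tree and apply H\"older's inequality.

For (iii), note that the probability of a collision in an interval, given the paths up to the beginning of the preceding interval, is at most $Ca/\sqrt t$. So collisions in $k$ intervals have probability at most $C(a/\sqrt t)^{(k-1)/2}$, for any initial points. Use Cauchy-Schwarz and the Gaussian decay, in the initial points, of the probability of being connected.
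\end{proof}

For a finite set $A$ of paths, let $\one(A)$ be the indicator that no two of them collide. The Ursell function $u(A)$ is the sum of $(-1)^{|G|}$ over the connected spanning subgraphs $G$ of the collision graph of $A$, where $|G|$ is the number of edges.

\begin{lemma}\label{lm:ursell}
For $\omega\in A$ and $M\ge1$,
\[
\Big|\one(A)-\sum_{\substack{\omega\in B\subset A\\|B|\le M}}u(B)\one(A\setminus B)\Big|\le C_M\sum_{\substack{\omega\in B\subset A,\ B\text{ connected}\\|B|=M+1}}\one(A\setminus B).
\]
\end{lemma}

\begin{proof}
Expanding $\one(A)$ in graphs and isolating the component of $\omega$, we find $\one(A)=\sum_{B\ni\omega}u(B)\one(A\setminus B)$. So the left-hand side vanishes if the component of $\omega$ in the collision graph has at most $M$ elements. Otherwise $\one(A)=0$, and every connected $B\ni\omega$ with $|B|\le M$ is contained in a connected $B'$ with $|B'|=M+1$. Since $\one(A\setminus B)\le\one(A\setminus B')$ and $|u(B)|\le C_M$, the claim follows.
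\end{proof}

It is convenient to expand first along geometric sequences. Fix an integer $q\ge2$. For non-integer $\gamma>0$, let $\cE_\gamma$ be the set of sequences of the form
\begin{equation}\label{eq:Egamma}
f_k=\sum_{0\le j<\gamma}\sum_{l=0}^Jc_{jl}\,q^{-jk}k^l+O(q^{-\gamma k}),\qquad k\ge0.
\end{equation}
A family is \emph{bounded in} $\cE_\gamma$ if $J$, the coefficients and the implicit constant are bounded. With $(Tf)_k=f_{k+1}$, we set
\begin{equation}\label{eq:DJ}
D_J=\prod_{|j|\le J}(T-q^{-j})^{J+1}.
\end{equation}
Then a bounded sequence satisfies
\begin{equation}\label{eq:crit}
f\in\cE_\gamma\quad\Longleftrightarrow\quad(D_Jf)_k=O(q^{-\gamma k})\text{ for some }J,
\end{equation}
with uniform control of the constants. In fact, each factor $T-q^{-j}$ has a bounded right inverse on sequences of order $q^{-\gamma k}$, given by a forward or backward geometric sum. The kernel of $D_J$ is spanned by $q^{-jk}k^l$, with $|j|\le J$ and $0\le l\le J$.

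A \emph{collision integral} is an integral over $n$ paths in $\bR^3$, on a time interval $[0,m]$, of the form
\[
I_a(F)=\int F\cdot\Pi_a\ d\omega_1\cdots d\omega_n .
\]
Here $\Pi_a$ is a product of indicators of events
\begin{equation}\label{eq:event}
\{\omega_i(t)-\omega_j(t)\in aB\text{ for some }t\in[l,l+1)\},
\end{equation}
where $l$ is an integer and $B$ is a closed unit ball containing the origin (which may vary from factor to factor). Moreover, $F$ is a Schwartz function of some of the positions $\omega_i(l)$ at integer times, including at least one position on every path. The following proposition is proven in Appendix~\ref{app}.

\begin{prop}\label{prop:coll}
Fix $n$, $m$ and the number of factors. For every $\gamma$, the sequences $k\mapsto I_{a_1q^{-k}}(F)$ are bounded in $\cE_\gamma$ by a Schwartz seminorm of $F$, uniformly in $a_1\in[1/q,1]$ and in the choice of the balls.
\end{prop}

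\section{Local uniformity of low-energy states}\label{sec:rigid}

In this section all particle numbers are $n=N+O(1)$. For $B\ge1$, we call $\Phi$ \emph{$B$-regular} if $|\Phi|_4+|K\Phi|_4\le B$. By \eqref{eq:ampl1}, $P_t$ maps unit vectors to $Ct^{-C}$-regular vectors, for $t\le1$. The next proposition says that, between regular vectors, $\al_x$ has modulus one and is constant in space and time, up to a power of $\eps$.

\begin{prop}\label{prop:rigid}
We have $\mu_n=1+O(\eps^\delta)$. Let $g,g'$ be real functions supported in a common unit ball, with $\int g=\int g'=1$ and with $C^4$ norms at most $B$. If $\Phi,\Phi'$ are $B$-regular, then
\begin{align}
|\la\Phi',(\al^*(g)\al(g')-1)\Phi\ra|&\le CB^C\eps^\delta,\label{eq:rigid1}\\
|\la\Phi',\al(g)K\Phi\ra-\la K\Phi',\al(g)\Phi\ra|&\le CB^C\eps^\delta.\label{eq:rigid2}
\end{align}
\end{prop}

We need three lemmas. In the first one, $x$ is either a point, in which case $d(x)=\infty$, or a pair of points, in which case $d(x)=|x_1-x_2|$, $\al_x=\al_{x_1}\al_{x_2}$ and $\al(p_t^x)=\al(p_t^{x_1})\al(p_t^{x_2})$.

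\begin{lemma}\label{lm:cont}
For $\eps\le t\le1$,
\begin{equation}\label{eq:follow}
\|\al_xP_t\Phi-P_t\al(p_t^x)\Phi\|\le C\big(t+\eps/d(x)\big)^{1/2}|\Phi|_3.
\end{equation}
If $\Phi$ is $B$-regular, $|x-x'|\le t$ and $0\le s\le t^2$, then
\begin{equation}\label{eq:cont}
\|P_s\al_x\Phi-\al_{x'}\Phi\|\le CB\big(t+\eps/d(x)+\eps/d(x')\big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $D$ be the difference of the two sides of the upper bound \eqref{eq:drop}, iterated if $x$ is a pair. Its kernel is non-negative and comes from configurations in which a path ending at $x$ collides. Two paths ending at $x_1$ and $x_2$ collide with probability at most $Ca/d(x)$. Any other colliding path $\omega$ is selected by $\eps^{-1}\int d\omega\,\al^*_{\omega(t)}(\cdots)\al_{\omega(0)}$. By Lemma~\ref{lm:tree}(i),
\[
|\la\Xi,D\Phi\ra|\le C(t+\eps/d(x))\,|\Xi|_1|\Phi|_3 .
\]
Choosing $\Xi=D\Phi$, for which $|\Xi|_1\le C|\Phi|_3$, we obtain \eqref{eq:follow}. If $\Phi$ is regular, then $|\Phi-P_t\Phi|_2\le CBt$, and we can replace $\al_x\Phi$ by $P_t\al(p_t^x)\Phi$. Since $\|p_t^x-p_t^{x'}\|_1\le C\sqrt t$ and $\|(1-P_s)P_t\|\le t$, we get \eqref{eq:cont}.
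\end{proof}

Next, we make the first particle distinguishable, and we let $\widetilde K=H_n-E_n\ge0$ act on $L^2(\Lambda;\cH_{n-1})$. On this space, $\Delta$ acts on the first particle, and $K$ and $P_s$ act on the others. For $s>0$, define the bounded non-negative operators
\[
K_s=\frac{1-P_s}s,\qquad T_s=\frac{1-e^{s\Delta}}s,\qquad A_s=\frac{1-e^{s\Delta}P_s}s=K_s+P_sT_s.
\]
Let $\beta_s(x)=s^{-3/2}\beta_1(x/\sqrt s)$, for a smooth even probability density $\beta_1$ supported in the unit ball, and let $\varrho_x=\varrho(\beta_s(\cdot-x))$. We call $w$ \emph{elementary} if
\[
w(x)=f(x)\Phi\qquad\text{or}\qquad w(x)=f(x)\al_{x+h}\Phi,
\]
with $\Phi$ a $B$-regular vector, $\|f\|_{C^1}\le B$ and $h\in\Lambda$.

\begin{lemma}\label{lm:tagged}
Let $\eps^{1/2}\le s\le1$. Let $w,w'$ be elementary, with $w'$ supported in a ball of radius $B$. Then
\[
s^{-1}\la w',(1-e^{-s\widetilde K})w\ra=\la w',(A_s+\varrho_x-\mu_n)w\ra+O(B^Cs^{1/6}).
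\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lm:ursell} with $M=2$ to the path of the first particle. By Lemma~\ref{lm:tree}(ii), the remainder is $O(B^Cs^2)$. Up to this error, $\la w',e^{-s\widetilde K}w\ra$ equals
\[
e^{s\mu_n}\la w',(1-sA_s)w\ra-\frac{1+O(s)}\eps\int\limits_{\omega,\omega'\text{ collide}}\big\la\al_{\omega'(s)}w'(\omega(s)),P_s\,\al_{\omega'(0)}w(\omega(0))\big\ra\,d\omega\,d\omega'.
\]
By \eqref{eq:cont} with $t=s^{1/3}$, we have $s\la w',A_sw\ra=O(B^Cs^{1/6})$. Fix $x=\omega(s)$ in the integral. The remaining measure has mass $\eps s(1+O(\eps/\sqrt s))$. After normalization, the four endpoints lie within distance $s^{1/3}$ of $x$, up to an event of probability $O(s)$. The differences $z=\omega-\omega'$ at times $0$ and $s$ have densities at most $C/(s|z|)$, so that the terms $\eps/d$ in \eqref{eq:cont} have mean $O(\eps/s)$. We can therefore replace the integrand by $\int\beta_s(y-x)\la\al_yw'(x),\al_yw(x)\ra dy=\la w'(x),\varrho_xw(x)\ra$, with mean error $O(B^Cs^{1/6})$.
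\end{proof}

The following lemma is the main step of this section.

\begin{lemma}\label{lm:density}
We have $\mu_n=1+O(\eps^\delta)$. If $\Phi$ is $B$-regular and $g$ is supported in a unit ball, then
\[
\big\|\big(\varrho(g)-\textstyle\int g\big)\Phi\big\|\le CB^C\eps^\delta\|g\|_{C^1}.
\]
\end{lemma}

\begin{proof}
Assume $\|g\|_{C^1}=1$. Let $s=\eps^{1/2}$ and $R=\eps^{-c}$. We choose $c>0$ so small that all errors $R^Cs^{1/12}$ below are $O(R^{-1})$. Define
\[
W=R\min\big\{1,|\varrho(g)-\textstyle\int g|\big\}.
\]
Let $\lambda_n\in[-R,0]$ be the lowest eigenvalue of $K-W$ on $\cH_n$, and let $\Xi\ge0$ be a normalized eigenvector. We write $\bE$ for the expectation with respect to $\Xi^2$. From $\Xi\le CP_{1/R}\Xi$ and $K\Xi=(W+\lambda_n)\Xi$, we see that $\Xi$ is $R^C$-regular. Set $v(x)=\al_x\Xi$. By Lemma~\ref{lm:local}, the integral of $\|v\|^2$ over any unit cube is bounded. By \eqref{eq:cont}, up to $O(R^Cs^{1/6})$,
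\begin{equation}\label{eq:vrho}
\|v(x)\|^2\simeq\bE\varrho_x,\qquad\la v(x),\varrho_yv(x)\ra\simeq\bE\varrho_x\varrho_y.
\end{equation}

\emph{Step 1: an effective operator.} On $L^2(\Lambda;\cH_{n-1})$, let $\cQ=A_s+\varrho_x-\mu_n-W-\lambda_n$. If $w$ is a sum of at most two elementary functions with $B=R^C$, supported in a ball of radius $CR$, then
\begin{equation}\label{eq:Q}
\la w,\cQ w\ra\ge-C/R,\qquad|\la w,\cQ v\ra|\le C/R,\qquad\la w,(K_s-W-\lambda_{n-1})w\ra\ge-C/R.
\end{equation}
To prove this, notice that removing a particle changes $W$ by at most $R\eps$, and that $\|(1-e^{-u\widetilde K})w\|\le R^Cs^{1/12}$ for $0<u\le s$, by Lemma~\ref{lm:tagged}. The bound $\widetilde K-W\ge\lambda_n$ holds also without permutation symmetry. Expand $e^{-s(\widetilde K-W-\lambda_n)}\le1$ to first order in $W+\lambda_n$ and apply Lemma~\ref{lm:tagged}; this gives the first inequality. The third follows from the same expansion for $K-W\ge\lambda_{n-1}$. The second follows from Lemma~\ref{lm:tagged} and from $(1-e^{-s\widetilde K})v=\int_0^se^{-u\widetilde K}(W+\lambda_n)v\,du$.

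We also use the localization formula
\begin{equation}\label{eq:ims}
\la fw,\cQ fw\ra-\operatorname{Re}\la f^2w,\cQ w\ra=\frac1{2s}\iint p_s(x-y)(f(x)-f(y))^2\la w(x),P_sw(y)\ra\,dx\,dy.
\end{equation}

\emph{Step 2: averages over large balls.} For $1\le r\le R$, let $f$ be a smooth cutoff on the scale $r$, equal to one on a ball of radius $r$ and supported in the concentric ball of radius $2r$. Set $\mu_n'=\mu_n+\lambda_n-\lambda_{n-1}$. For $w=v$, the right-hand side of \eqref{eq:ims} is $O(r)$. With \eqref{eq:vrho} and the last two bounds in \eqref{eq:Q}, we get
\begin{equation}\label{eq:A}
\la fv,P_sT_sfv\ra+\int f^2\,\bE\varrho_x^2\le\mu_n'\int f^2\,\bE\varrho_x+Cr.
\end{equation}
The first bound in \eqref{eq:Q}, for $n+1$ particles and $w=f\Xi$, gives
\begin{equation}\label{eq:B}
\mu_{n+1}'\int f^2\le\int f^2\,\bE\varrho_x+Cr.
\end{equation}
Take $r=R$ and average over the center of the ball. The mean of $\varrho_x$ over $\Lambda$ is $1+O(L^{-3})$. Hence \eqref{eq:A} and Jensen's inequality give $\mu'_n\ge1-CR^{-2}$, and \eqref{eq:B} gives $\mu'_{n+1}\le1+CR^{-2}$. Since this holds for all $n=N+O(1)$, we have $\mu_n'=1+O(R^{-2})$. The same argument with $W=0$ proves the claim about $\mu_n$. Going back to \eqref{eq:A} and \eqref{eq:B}, we find, for every center,
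\begin{equation}\label{eq:avg}
\la fv,P_sT_sfv\ra+\int f^2\,\bE(\varrho_x-1)^2\le Cr.
\end{equation}

\emph{Step 3: differences.} Let $|h|\le R^{1/4}$ and $w(x)=v(x+h)-v(x)$. We have $|1-e^{ih\cdot p}|^2\le CR^{1/2}(1-e^{-sp^2})/s$, and $P_{s/2}v$ is close to $v$ by \eqref{eq:cont}. Thus \eqref{eq:avg} shows that the integral of $\|w\|^2$ over any ball of radius $CR$ is $O(R^{3/2})$.

Let $\cQ_h$ be $\cQ$ with $\varrho_x$ replaced by $\varrho_{x+h}$. By translation, \eqref{eq:Q} holds also for $\cQ_h$ and $v_h=v(\cdot+h)$. Moreover,
\[
\tfrac12(\cQ+\cQ_h)w=\cQ_hv_h-\cQ v-\tfrac12(\varrho_{x+h}-\varrho_x)(v_h+v).
\]
Take the real part of the inner product with $f^2w$, for $r=R$. By \eqref{eq:vrho}, the last term contributes $-\frac12\int f^2\,\bE(\varrho_{x+h}-\varrho_x)^2$. By \eqref{eq:Q} and \eqref{eq:ims}, the left-hand side contributes at least $-CR^{-2}R^{3/2}$. Therefore
\[
\int f^2\,\bE(\varrho_{x+h}-\varrho_x)^2\le CR^{-1/2}.
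\]
Write $\varrho_x-1=(\varrho_x-\varrho_{x+h})+(\varrho_{x+h}-1)$, average over $h$, and use \eqref{eq:avg} with $r=2R^{1/4}$. It follows that the integral of $\bE(\varrho_x-1)^2$ over any unit ball is $O(R^{-1/2})$.

We conclude that $-\lambda_n\le\bE W\le CR^{3/4}$, which means
\[
\min\big\{1,|\varrho(g)-\textstyle\int g|\big\}\le K/R+CR^{-1/4}.
\]
For $B$-regular $\Phi$ we have $\|\varrho(g)^2\Phi\|\le CB$, by normal ordering. The lemma follows from Cauchy-Schwarz.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:rigid}]
In this proof, \emph{small} means $O(B^C\eps^\delta)$. Auxiliary times are taken equal to small positive powers of $\eps$, so that their inverse powers do not spoil the bounds obtained before.

Let $\beta$ be a translate of $\beta_t$. Let $b=\beta$, or $b=p_t^x$ with $x\in\operatorname{supp}\beta$. We have
\[
\big(\al^*(\beta)\al(b)-\varrho(\beta)\big)\Phi=\int\beta(y)\,\al_y^*\big(\al(b)-\al_y\big)\Phi\,dy.
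\]
Compute the squared norm by normal ordering and apply \eqref{eq:cont}. With Lemma~\ref{lm:density}, we get
\begin{equation}\label{eq:unit}
\|\al^*(\beta)\al(b)\Phi-\Phi\|\le CB^C(t^{1/6}+\eps^\delta t^{-C}).
\end{equation}

Next we bound the current. For a real vector field $\zeta$, let $J(\zeta)=\frac\eps2\sum_j\{\zeta(x_j),-i\nabla_j\}$. The diamagnetic inequality for the vector potentials $\pm\eps^{1/2}\zeta$ reads
\[
\pm2J(\zeta)\le\eps^{1/2}\big(K+\varrho(|\zeta|^2)\big).
\]
Let $\Phi''=P_t\al^*(\beta)\Phi'$, which is $CBt^{-C}$-regular. For a unit vector $\mathbf e$,
\begin{equation}\label{eq:current}
\int\beta(x)\la\al_x\Phi'',\mathbf e\cdot\nabla\al_x\Phi\ra\,dx=\big\la\Phi'',\big(iJ(\beta\mathbf e)-\tfrac12\varrho(\mathbf e\cdot\nabla\beta)\big)\Phi\big\ra
\end{equation}
is therefore small. By \eqref{eq:follow}, the commutation relations and \eqref{eq:unit}, $\|\al_x\Phi''-\Phi'\|$ is small for $x\in\operatorname{supp}\beta$. Replace $\al_x\Phi''$ by $\Phi'$ in \eqref{eq:current} and integrate over the center of $\beta$. The error is controlled by the local $L^2$ norm of $\nabla\al_x\Phi$, which is bounded by Lemma~\ref{lm:local}. We find that $\la\Phi',\al(\dv\zeta)\Phi\ra$ is small, if $\zeta$ is supported in a ball of radius $2$ and $\|\zeta\|_{C^2}\le B$. Choosing $\Phi'=P_{t'}\al(\dv\zeta)\Phi$ and using \eqref{eq:cont}, we obtain
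\begin{equation}\label{eq:grad}
\|\al(\dv\zeta)\Phi\|\le CB^C\eps^\delta.
\end{equation}

The functions $g-\beta$ and $g'-\beta$ have integral zero, so they are divergences. Thus \eqref{eq:grad} and \eqref{eq:unit}, with a new choice of $t$, give \eqref{eq:rigid1}. For \eqref{eq:rigid2}, apply Lemma~\ref{lm:tagged} to $w'=g\Phi'$ and $w=\al_x\Phi$:
\[
\begin{split}
\la\Phi',(\al(g)K_s-K_s\al(g))\Phi\ra=\;&\la P_s\Phi',\al(T_sg)\Phi\ra\\
&+\int g(x)\la(\varrho_x-\mu_n)\Phi',\al_x\Phi\ra\,dx+O(B^Cs^{1/6}).
\end{split}
\]
The right-hand side is small, by $\|T_sg+\Delta g\|_1\le CBs$, \eqref{eq:grad} and Lemma~\ref{lm:density}. Since $K_s=s^{-1}\int_0^sP_uK\,du$, Lemma~\ref{lm:cont} allows us to replace $K_s$ by $K$ on the left-hand side.
\end{proof}

\section{Correlation functions}\label{sec:corr}

Fix a time step $\tau\in[\eps^{1/10},\eps^\sigma]$, for some $\sigma>0$, and let $S=\exp[-\tau(H-E_N-\cN+N)]$. We consider polynomials in commuting variables $\al_t(x),\ba_t(x)$, with $t\in\tau\bZ$ and $x\in\Lambda$. The expectation of a monomial is defined as
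\[
\la\Psi,\ \cdots S\,O_{t+\tau}\,S\,O_t\,S\cdots\Psi\ra,
\]
where $O_t$ is the product of the operators $\al_x,\al_x^*$ corresponding to its factors at time $t$, with \emph{annihilation operators on the left}. We denote the resulting linear functional by $\la\,\cdot\,\ra$. All monomials that we use are products of a bounded number of \emph{neutral} factors, i.e.\ factors with equally many $\al$ and $\ba$, all located in a time interval of length $O(\tau)$. Different factors can be arbitrarily far apart. By \eqref{eq:mu}, replacing every $S$ by $P_\tau$ then changes the expectation by a bounded factor.

Normal ordering $O_t$ produces \emph{contractions}, in which a pair $\al_t(x)\ba_t(y)$ is replaced by $\eps\delta(x-y)$. If $O$ is a normally ordered product of operators at arbitrary points, then \eqref{eq:drop}, its adjoint and Lemma~\ref{lm:ampl} give, for every $m$ and a suitable $m'$,
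\begin{equation}\label{eq:block}
|P_{\tau/2}\,O\,P_{\tau/2}\Phi|_m\le C|\Phi|_{m'}.
\end{equation}
Consequently, \emph{the expectation of a polynomial is bounded by a constant times the sum, over all sets of contractions, of the total variations of the contracted kernels}.

Let $M\ge2$. With paths $\omega_i$ defined on $[t,t+\tau]$, we introduce the formal sum
\begin{equation}\label{eq:U}
\cU=\sum_{t\in\tau\bZ}\sum_{k=2}^M\frac{\eps^{1-k}e^{k\tau}}{k!}\int u(\omega_1,\dots,\omega_k)\prod_{i=1}^k\ba_{t+\tau}(\omega_i(t+\tau))\,\al_t(\omega_i(t))\,d\omega_i.
\end{equation}
Commute an operator $\al_x$ through the creation operators at the same time, and apply Lemma~\ref{lm:ursell} to the path ending at $x$ in the Feynman-Kac formula for $\al_xS$. Selecting the other paths of $B$ with $\eps^{-1}\al^*(\cdots)\al$, we find
\begin{equation}\label{eq:SD}
\la\al_t(x)F\ra=\Big\la\Big(e^\tau\al_{t-\tau}(p_\tau^x)+\frac{\delta\,\cU}{\delta\ba_t(x)}+\eps\frac{\delta}{\delta\ba_t(x)}\Big)F\Big\ra+\text{remainder}.
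\end{equation}
The remainder is bounded by the analogous term with $k=M+1$, with $u$ replaced by $C_M$ times the indicator of connectedness, and with the kernel of $F$ replaced by its modulus. There is a time-reversed identity for $\ba_t(x)$.

We call the terms of $\cU/\eps$ \emph{vertices}. A \emph{graph} is a product of vertices with some contractions. Contractions glue the paths of different vertices into longer Brownian paths, which we call \emph{lines}. Uncontracted ends of lines are called \emph{legs}. Every line carries one factor $\eps^{-1}$, and the lines of a connected graph are connected by collisions. Hence, by Lemma~\ref{lm:tree}(ii), $\eps$ times a connected graph with $n$ lines has total variation
\begin{equation}\label{eq:size}
O(\tau^{n-1})\quad\text{per unit volume,}
\end{equation}
and it decays exponentially on the scale $\sqrt\tau$. Suppose that $r\ge1$ of the ends are contracted with fields $\al(g)$ or $\ba(g)$, with $\|g\|_1\le C$ and $\eps\|g\|_\infty\le\tau^2$. Since $n\ge2$, the resulting total variation is at most
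\begin{equation}\label{eq:roots}
C\tau^{n-1}\tau^{2(r-1)}\le C\tau^r.
\end{equation}

From now on, we call an error \emph{negligible} if it is $O(\eps^{\gamma_M})$, with $\gamma_M\to\infty$ as $M\to\infty$. By \eqref{eq:size}, remainders in \eqref{eq:SD} are negligible. So are connected graphs with more than $M$ vertices, per unit volume. Indeed, either such a graph has at least $M^{1/3}$ lines, and we use \eqref{eq:size}, or it has collisions in at least $M^{2/3}$ time steps, and we use Lemma~\ref{lm:tree}(iii).

We can now show that products of many fluctuations are very small. Set $g_x=p^x_{\tau/2}$.

\begin{prop}\label{prop:flat}
There are absolute constants $\delta,\sigma_1>0$ with the following property. Let $\tau$ be comparable to $\eps^\sigma$, with $0<\sigma\le\sigma_1$. Let $Z_1,\dots,Z_m$ be of the form
\[
Z=\ba_t(g_x)\al_{t'}(g_{x'})-1,\qquad|t-t'|+|x-x'|\le3\tau.
\]
Let $F$ be a product of neutral monomials in fields $\al_t(g_x),\ba_t(g_x)$. Then
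\[
|\la Z_1\cdots Z_mF\ra|\le C\eps^{\delta m},
\]
uniformly in the positions of the factors.
\end{prop}

\begin{proof}
We use a finer step $\tau_0$, comparable to $\eps^{2\sigma_1}$, such that $n_0=\tau/\tau_0$ is an integer. For $u\in\tau_0\bZ\cap[t,t+\tau)$ we write, omitting the test functions,
\[
Z=(\ba_u\al_u-1)+(\ba_t-\ba_u)\al_{t'}+\ba_u(\al_{t'}-\al_u).
\]
Average over $u$ and split the differences into steps of length $\tau_0$. Up to a bounded constant, $Z$ becomes an average of terms containing one \emph{marked} factor and at most one further field. The marked factor is
\begin{equation}\label{eq:marked}
\ba_s\al_s-1,\qquad\pm n_0(\al_{s+\tau_0}-\al_s)\qquad\text{or}\qquad\pm n_0(\ba_s-\ba_{s+\tau_0}),
\end{equation}
and its time $s$ takes each value with probability at most $C/n_0$. We do this independently for $Z_1,\dots,Z_m$. A marked factor is \emph{isolated} if no other field lies within a time distance $10\tau_0$. The probability that $j$ marked factors are not isolated is at most $Cn_0^{-j/2}$.

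Non-isolated factors contribute a bounded amount. This is clear for the first type in \eqref{eq:marked}. To the others we apply \eqref{eq:SD} with step $\tau_0$, one after the other. Each difference is then either replaced by a field with test function $(e^{\tau_0(\Delta+1)}-1)g_x$, whose $L^1$ norm is $O(1/n_0)$, or contracted with a graph or with another smeared field. By \eqref{eq:roots}, each contracted difference yields a factor $\tau_0\le1/n_0$. This compensates the prefactors $n_0$. The new legs stay away from the isolated factors.

An isolated factor, together with two factors of the transfer operator on each side, is an operator $Y$ with norm $O(\tau_0^{-C}\eps^\delta)$. This follows from Prop.~\ref{prop:rigid}, since the tails of $g_x$ outside a unit ball are exponentially small. We fix $\sigma_1$ so small that $n_0\|Y\|\le C\eps^{\delta/2}$. By \eqref{eq:drop}, Cauchy-Schwarz and \eqref{eq:ampl2}, for every $k$ there is $k'$ with
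\[
|P_{\tau_0}\Xi|_k\le C\|\Xi\|^{1/2}|\Xi|_{k'}^{1/2}.
\]
Since $|Y\Phi|_{k'}\le Cn_0|\Phi|_{k'+2}$, we get $|P_{\tau_0}Y\Phi|_k\le C\eps^{\delta/4}|\Phi|_{k'+2}$. Combining this with \eqref{eq:block}, we gain $\eps^{\delta/4}$ for each isolated factor. In total, for $M$ large enough, the expectation is bounded by $C(\eps^{\delta/4}+n_0^{-1/2})^m$. Since $n_0\ge c\eps^{-\sigma_1}$, this proves the claim with a smaller $\delta$.
\end{proof}

\section{Reduction to an effective lattice action}\label{sec:lattice}

We fix $\delta\le1/4$ as in Prop.~\ref{prop:flat}, and then a sufficiently small absolute constant $\sigma>0$. In what follows, exponents in factors $\tau^{-C}$ are absolute constants, so that we can assume $\tau^{-C}\le\eps^{-\delta/100}$. Multiplicative constants may depend on all orders of truncation.

To keep track of the dependence on $\eps$, we fix a small $\eps_0$ and only consider
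\begin{equation}\label{eq:window}
\eps=\eps_0q^{-k},\qquad0\le k\le k_0,
\end{equation}
with $k_0$ independent of $\eps_0$. We take $\tau=\eps_0^\sigma$, and $L\in\tau\bN$ comparable to a fixed negative power of $\eps_0$. Thus $\tau$ and $L$ do not depend on $k$.

We introduce fields on the lattice of points $z=(t,x)$, with $t\in\tau\bZ$ and $x\in\tau\bZ^3\cap\Lambda$:
\[
\chi_z=\al_t(g_x)+\zeta_z,\qquad\bc_z=\ba_{t+\tau}(g_x)+\bar\zeta_z.
\]
Here $\zeta_z$ are independent centered complex Gaussian variables with $\bE|\zeta_z|^2=\eps/w$, where $w=e^\tau\tau^3$. We include their expectation in $\la\,\cdot\,\ra$. For equal or adjacent sites, let $Z_{zz'}=\bc_z\chi_{z'}-1$. Since $(\eps/w)^{1/2}\le\eps^\delta$, Prop.~\ref{prop:flat} gives
\begin{equation}\label{eq:Zsmall}
|\la Z_{z_1z_1'}\cdots Z_{z_mz_m'}F\ra|\le C\eps^{\delta m}
\end{equation}
for every product $F$ of neutral monomials in $\chi,\bc$.

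From now on we treat $\al,\ba,\chi,\bc$ as independent variables. For two differential operators with polynomial coefficients, we write $X\equiv Y$ if $\la XF\ra-\la YF\ra$ is negligible, whenever $F$ is a polynomial in $\chi,\bc$ of bounded degree, whose coefficients have $\ell^1$ norm $\|F\|_1\le1$. Gaussian integration by parts gives
\begin{equation}\label{eq:gauss}
w\big(\chi_z-\al_t(g_x)\big)\equiv\eps\,\partial_{\bc_z},\qquad w\big(\bc_z-\ba_{t+\tau}(g_x)\big)\equiv\eps\,\partial_{\chi_z}.
\end{equation}
These identities are exact, and they also hold if $F$ depends on $\al,\ba$. By Poisson summation, $w\sum_xg_x(y)g_x(y')=e^\tau p_\tau(y-y')(1+O(e^{-c/\tau}))$. In \eqref{eq:SD}, the derivative acts also through $\bc$. Rewriting this part with \eqref{eq:gauss}, we cancel the term $e^\tau\al_{t-\tau}(p_\tau^y)$. We arrive at the replacement rules
\begin{equation}\label{eq:rules}
\begin{split}
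\al_t(y)&\to\psi_t(y)+\frac{\delta\,\cU}{\delta\ba_t(y)}+\eps\frac\delta{\delta\ba_t(y)},\qquad\psi_t(y)=w\sum_xg_x(y)\chi_{t-\tau,x},\\
\ba_t(y)&\to\bar\psi_t(y)+\frac{\delta\,\cU}{\delta\al_t(y)}+\eps\frac\delta{\delta\al_t(y)},\qquad\bar\psi_t(y)=w\sum_xg_x(y)\bc_{t,x},
\end{split}
\end{equation}
where the derivatives are now taken at fixed $\chi,\bc$.

Starting from a polynomial $X$ in $\al,\ba$, we apply \eqref{eq:rules} to one leg after the other. Each step turns a leg into $\psi$ or $\bar\psi$, attaches a new vertex to it, or contracts it with another leg. We discard a term as soon as it has more than $M$ vertices. The procedure terminates and, as shown in Sect.~\ref{sec:corr}, all errors are negligible. The rules \eqref{eq:rules} are the usual recursion generating Wick pairings. Hence $X\equiv\widehat X$, where $\widehat X$ is the sum of all graphs connected to $X$, with at most $M$ vertices, with legs $\psi,\bar\psi$, and with the symmetry factors of the expansion of $Xe^{\cU/\eps}$.

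Let $\cV/\eps$ be the sum of all connected graphs with at most $M$ vertices, with legs $\psi,\bar\psi$. Differentiating $\cV$ amounts to marking a leg, so that $\widehat{\al_t(y)}=\psi_t(y)+\delta\cV/\delta\bar\psi_t(y)$. Thus \eqref{eq:gauss} becomes
\begin{equation}\label{eq:SDchi}
\frac{\partial\cS}{\partial\bc_z}\equiv\frac\eps w\,\partial_{\bc_z},\qquad\frac{\partial\cS}{\partial\chi_z}\equiv\frac\eps w\,\partial_{\chi_z},\qquad\text{with}\quad\cS=\sum_z\bc_z\chi_z-\frac1w\sum_t\int\bar\psi_t\psi_t-\frac{\cV}w.
\end{equation}
The action $\cS$ is a sum of neutral monomials with real coefficients. It is invariant under lattice translations and spatial reflections. We write $\cS=\cS_0+\cS_1$, where
\[
\cS_0=\sum_z\bc_z\chi_z-\sum_{t,x,x'}\pi(x'-x)\,\bc_{t+\tau,x'}\chi_{t,x}
\]
and $\pi$ is the probability distribution on the spatial lattice proportional to $p_\tau$. By \eqref{eq:size}, the coefficients of $\cS_1$ have absolute sum $O(\tau)$ per site. Its monomials extend over $O(1)$ time steps, and they decay exponentially on the spatial scale $\sqrt\tau$. For constant fields with $\bc\chi=n$, the value of $\cS_1$ per site is
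\begin{equation}\label{eq:const}
-\tau n+\tau n^2/2+(\text{a polynomial in $n$ with coefficients }O(\tau^2)).
\end{equation}
The first term comes from the factor $e^\tau$ in $w$, and the second from the vertex with two paths, by Lemma~\ref{lm:tree}(i). The other graphs with two lines require collisions in two consecutive steps. This event has measure $O(\eps^2)$, by Lemma~\ref{lm:tree}(i) for $t=\tau$ and $t=2\tau$.

We need three further polynomials. The first represents the energy. By \eqref{eq:Gamma}, $\Gamma_r$ is the expectation of $X_r=\bE\int g_0(x)\ba_0(x+rh)\al_0(x)dx$; there is no self-contraction, since $|h|\ge1/2$. Thus $\Gamma_r-\la\widehat X_r\ra$ is negligible. In the graphs of $\widehat X_r$ one line jumps by $rh$ at time zero, which does not affect Lemma~\ref{lm:tree}. We take $r=r_0a$, with $r_0\le a^3$ independent of $k$.

The other two express conservation laws. In the factor $S$ between the times $t$ and $t+\tau$, insert $\eps L^{-3}\sum_jo(\omega_j)$ in the Feynman-Kac formula, with $o=1$ or $o(\omega)=\omega(t+\tau)-\omega(t)$. Apply Lemma~\ref{lm:ursell} to $\omega_j$, and then the rules \eqref{eq:rules}. We obtain polynomials $\mathsf N_t$ and $\mathsf P_t$ in $\chi,\bc$, which are spatial averages of local polynomials. They have the form
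\begin{equation}\label{eq:NP}
\frac{e^\tau}{L^3}\int o(\omega)\,\bar\psi_{t+\tau}(\omega(t+\tau))\,\psi_t(\omega(t))\,d\omega+(\text{graphs with at least two lines}).
\end{equation}
By \eqref{eq:size}, the last part has $\ell^1$ norm $O(\tau)$ for $\mathsf N_t$ and $O(\tau^{3/2})$ for $\mathsf P_t$. Up to negligible errors,
\begin{equation}\label{eq:cons}
|\la(\mathsf N_t-1)F\ra|+|\la\mathsf P_tF\ra|\le CL^{-3}\|F\|_1.
\end{equation}
For $\mathsf N_t$, this holds because the number of paths is $N+O(1)$. For $\mathsf P_t$, observe that a common drift of all paths does not affect collisions. Inserting the total displacement therefore amounts to inserting $2\tau\sum_j\nabla_j$, up to a sign. This operator commutes with $S$ and annihilates $\Psi$, and its commutator with a field replaces $g_x$ by $\pm\nabla g_x$.

Finally, we describe how all these polynomials depend on $k$ in \eqref{eq:window}. Up to errors smaller than any power of $\eps$, we can lift the paths to $\bR^3$ and discard monomials with spatial diameter larger than $\sqrt\tau\log^2\eps_0$. Rescale time by $\tau$ and space by $\sqrt\tau$, and extend all lines freely to a common time interval. Then
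\begin{equation}\label{eq:coef}
\parbox{0.85\textwidth}{\emph{every coefficient of $\cS$, $\mathsf N_t$, $\mathsf P_t$ and $\widehat X_r$ is a linear combination, with weights independent of $k$, of quantities $\eps^jI_{a/\sqrt\tau}(F)$, where $j\in\bZ$ is bounded and $F$ does not depend on $k$.}}
\end{equation}
The functions $F$ are Gaussians times polynomials, with seminorms bounded by powers of $|\log\eps_0|$. In the case of $\widehat X_r$, we first translate one half of the line with the jump by $-rh$. This shifts the centers of some balls in \eqref{eq:event} by $\pm r_0h$, and some arguments of $F$ by $r_0ah/\sqrt\tau$. We expand $F$ in this shift, up to a negligible error, and we average over $h$ at the end.

A connected graph with $n$ lines comes with $j=1-n$. Its collision integrals satisfy $I_{a'}(F)=O({a'}^{n-1})$ for all small $a'$, by Lemma~\ref{lm:tree}(ii). So their expansions in Prop.~\ref{prop:coll} start with a term of order ${a'}^{n-1}$ without logarithms. It follows that
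\begin{equation}\label{eq:freeze}
\parbox{0.85\textwidth}{\emph{the coefficients of $\cS$ (per site), $\mathsf N_t$ and $\mathsf P_t$ at $\eps$ and at $\eps_0$ differ by $O(\tau^{-C}\eps^{1/2})$ in $\ell^1$.}}
\end{equation}

\section{Density and phase variables}\label{sec:polar}

Formally, we now substitute $\chi=e^{\ph/2+\theta}$, $\bc=e^{\ph/2-\theta}$, and use $\ph$ and $\xi=\nabla\theta$ as variables. Here $\nabla$ and $\dv$ are differences on the four-dimensional lattice, not divided by the spacing. To be precise, let $\ph_z$ and $\xi_{zz'}$ be the Taylor polynomials of order $M$ of
\[
\log(1+Z_{zz})\qquad\text{and}\qquad\tfrac12\log(1+Z_{zz'})-\tfrac12\log(1+Z_{z'z}).
\]
Modulo terms containing more than $M$ factors $Z$, the variables $\chi_z,\bc_z$ are invertible, the sum of $\xi$ around a plaquette vanishes, and
\begin{equation}\label{eq:polar}
\bc_z\chi_z=e^{\ph_z},\qquad\chi_{z'}=\chi_z\,e^{(\ph_{z'}-\ph_z)/2+\xi_{zz'}},\qquad\bc_{z'}=\bc_z\,e^{(\ph_{z'}-\ph_z)/2-\xi_{zz'}}.
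\end{equation}
By \eqref{eq:Zsmall}, the omitted terms are negligible. With \eqref{eq:polar} we can move all fields of a neutral monomial to one site, along lattice paths chosen in a translation covariant way. The monomial becomes the exponential of a linear form in $y=(\ph,\xi)$. If the paths have total length $\ell$, the term of order $j$ of this exponential has $\ell^1$ norm at most $(C\ell)^j$, and it comes with a factor $\eps^{\delta j}$ in expectations. For all our monomials $\ell\le C\tau^{-1}$. So the errors made in this conversion are negligible too.

We denote the components of $y$ by $y_i$. For a polynomial $F$ in $y$, let $\|F\|_1$ be the $\ell^1$ norm of its coefficients. Let $\|F\|_\eta$ be the same norm with weight $\eta^d$ for monomials of degree $d$, where $\eta=\eps^{\delta/2}$. By \eqref{eq:Zsmall},
\begin{equation}\label{eq:eta}
|\la F\ra|\le C\|F\|_\eta,
\end{equation}
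with $C$ depending on the degree. We allow absolutely convergent sums of monomials of bounded degree.

\begin{prop}\label{prop:fixed}
Let $2\le m_0\le M$. There are polynomials $R_i$ in $y$, of degree at most $m_0$, and numbers $G_{ij}$, with
\[
\|R_i\|_\eta\le C\eps^{\delta/3}\eta,\qquad\sum_j|G_{ij}|\le C\tau^{-C},
\]
such that, for every polynomial $F$ in $y$ of bounded degree,
\begin{equation}\label{eq:fixed}
\Big|\la y_iF\ra-\Big\la R_iF+\eps\sum_jG_{ij}\frac{\partial F}{\partial y_j}\Big\ra\Big|\le C\eps^{\delta m_0/3}\|F\|_\eta+C\big(\eps^{-1}L^{-3}+\eps^{\gamma_M}\big)\|F\|_1,
\end{equation}
where $\gamma_M\to\infty$ as $M\to\infty$. The numbers $G_{ij}$ do not depend on $k$. The coefficients of $R_i$ are obtained from $1$, $\eps$ and the coefficients in \eqref{eq:coef} by a linear map independent of $k$, whose $\ell^1$ norm is at most $C\tau^{-Cm_0}$.
\end{prop}

\begin{proof}
Multiply the equations \eqref{eq:SDchi} by $\bc_z$ and $\chi_z$, respectively, and take sum and difference. Since $\chi\partial_\chi+\bc\partial_{\bc}=2\partial_\ph$ and $\chi\partial_\chi-\bc\partial_{\bc}=\partial_\theta=-\dv\partial_\xi$, we get
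\begin{equation}\label{eq:SDpolar}
\frac{\partial\cS}{\partial\ph_z}\equiv\frac\eps w(\partial_{\ph_z}+1),\qquad\dv\frac{\partial\cS}{\partial\xi}\equiv\frac\eps w\dv\partial_\xi.
\end{equation}
We supplement these equations with \eqref{eq:cons}. We expand $\partial\cS/\partial\ph$, $\partial\cS/\partial\xi$, $\mathsf N_t-1$ and $\mathsf P_t$ in $y$, up to order $m_0$. On the left-hand sides we keep only the linear parts, \emph{with coefficients evaluated at $\eps_0$}. All other terms are moved to the right, and we call them \emph{sources}.

The constant term of $\partial\cS/\partial\xi$ is translation invariant and drops out of the divergence. The other constant terms are $O(\tau^{-C}\eps^\delta)$, as we see by taking $F=1$ in the equations and using \eqref{eq:Zsmall}. The linear sources have coefficients $O(\tau^{-C}\eps^{1/2})$, by \eqref{eq:freeze}. Terms of degree $j\ge2$ have $\eta$-norm at most $C\tau^{-C}(\eta/\tau)^j$. So every source is the sum of a polynomial with $\eta$-norm $O(\tau^{-C}\eta^2)$, of a term $(\eps/w)\partial_{y_j}$ or none, and of errors as in \eqref{eq:fixed}.

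It remains to solve the linear system for $y$, with a kernel whose $\ell^1$ norm is $O(\tau^{-C})$. We treat separately the spatial averages of $y$ and the rest.

\emph{Non-zero spatial momenta.} The projection onto these modes has $\ell^1$ norm at most $2$. On them, $\xi=\nabla\theta$ with $\theta=\Delta^{-1}\dv\xi$, up to a negligible error; here we use that $\xi$ is closed and that $L$ is a fixed power of $\eps_0^{-1}$. The equations \eqref{eq:SDpolar} take the form
\[
\mathsf H\begin{pmatrix}\ph\\\theta\end{pmatrix}=\begin{pmatrix}f\\\dv J\end{pmatrix},
\]
where $f,J$ are sources and $\mathsf H$ is the Hessian of $\cS$ in $(\ph,\theta)$. Let $p=(\nu,\mathbf p)\in[-\pi,\pi]^4$ be the lattice momentum, and $\kappa=\min\{1,|\mathbf p|/\sqrt\tau\}$. The function $d(p)=1-\widehat\pi(\mathbf p)e^{-i\nu}$ satisfies
\[
\operatorname{Re}d\asymp\kappa^2+\nu^2,\qquad|d|\asymp\kappa^2+|\nu|.
\]
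The quadratic part of $\cS_0$ is $(\ph/2-\theta)\cdot d\,(\ph/2+\theta)$. Therefore
\[
\mathsf H(p)=\begin{pmatrix}\frac12\operatorname{Re}d&i\operatorname{Im}d\\-i\operatorname{Im}d&-2\operatorname{Re}d\end{pmatrix}+\tau\begin{pmatrix}1+O(\tau+\operatorname{Re}d)&O(|d|)\\O(|d|)&O(\operatorname{Re}d)\end{pmatrix}.
\]
The second matrix comes from $\cS_1$. Its diagonal entries are even in $p$, and all entries are even in $\mathbf p$. At $p=0$, the first entry is given by \eqref{eq:const} with $n=e^\ph$, and the others vanish by neutrality. It follows that
\[
-\det\mathsf H(p)=(|d|^2+2\tau\operatorname{Re}d)(1+O(\tau))\ge c\tau|p|^2.
\]
By Cramer's rule,
\[
\ph=\frac{\mathsf H_{\theta\theta}f-\mathsf H_{\ph\theta}\dv J}{\det\mathsf H},\qquad\xi=\nabla\,\frac{\mathsf H_{\ph\ph}\dv J-\mathsf H_{\theta\ph}f}{\det\mathsf H}.
\]
Each numerator vanishes to second order at $p=0$. Hence $y$ is obtained from $(f,J)$ through Fourier multipliers $b$ with $|\partial^jb(p)|\le C\tau^{-C}|p|^{-|j|}$ for $|j|\le5$. In a smooth dyadic decomposition in $|p|$, the kernel of each piece has $\ell^1$ norm $O(\tau^{-C})$, and periodization does not increase this norm. Since $|\mathbf p|\ge2\pi\tau/L$, only $O(\log(L/\tau))$ pieces are needed. This is $O(\tau^{-1})$.

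\emph{Spatial averages.} Let $\bar\ph_t$ be the spatial average of $\ph$ at time $t$. Let $\bar\xi_t^{\,0}$ be the average of $\xi$ over the bonds from $t$ to $t+\tau$, and let $\bar{\boldsymbol\xi}_t$ be the vector of its averages over spatial bonds. Set $u_t=(\bar\ph_t+\bar\ph_{t+\tau})/2-\bar\xi^{\,0}_t$. Using $\cS_0$ and the first term in \eqref{eq:NP}, we find that the linear parts of the two averaged equations \eqref{eq:SDpolar}, of $\mathsf N_t$ and of $\mathsf P_t$ are, up to signs,
\[
\bar\ph_t-\tfrac12(u_t+u_{t-\tau}),\qquad u_t-u_{t-\tau},\qquad u_t+u_{t-\tau}-\bar\ph_t,\qquad2\bar{\boldsymbol\xi}_t.
\]
These four expressions determine $\bar\ph_t$, $u_t$ and $\bar{\boldsymbol\xi}_t$, with bounded coefficients. By translation invariance, the remaining linear terms also depend only on the spatial averages. Their $\ell^1$ norm is $O(\sqrt\tau)$, because they come from monomials with total coefficient $O(\tau)$ which decay over $\tau^{-1/2}$ lattice spacings. A Neumann series completes the proof.
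\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix a non-integer $\gamma>0$ and $q\in\{2,3\}$. After $\delta$ and $\sigma$, which are absolute, we choose the remaining parameters in the order $r_0,m_0,L,M,k_0$.

First, let $r_0$ be a power of $\eps_0$ so high that $r=r_0a$ satisfies $r\le a^4$ and $\eps^{-2}r^{1/3}\le\eps^\gamma$. Fix $\gamma'$ with $r^{-2}\eps^{\gamma'}\le\eps^\gamma$. By Lemma~\ref{lm:energy}, if $L$ is large enough, it suffices to compute $\la\widehat X_r\ra$ up to $O(\eps^{\gamma'})$.

Let $F_0$ be the expansion of $\widehat X_r$ in $y$, up to order $m_0$. Then $\|F_0\|_\eta\le C$ and $\la\widehat X_r\ra=\la F_0\ra+O(\eps^{\delta m_0/3})$. Given $F_l$, we define $F_{l+1}$ as follows. We remove the constant term $F_l(0)$. We write every other monomial as $y_iF$, according to some fixed rule, and replace it by $R_iF+\eps\sum_jG_{ij}\partial F/\partial y_j$. By Prop.~\ref{prop:fixed},
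\[
\|F_{l+1}\|_\eta\le C\big(\eps^{\delta/3}+\eps\tau^{-C}\eta^{-2}\big)\|F_l\|_\eta\le C\eps^{\delta/3}\|F_l\|_\eta.
\]
For $l\le m_0$, the degree of $F_l$ is at most $m_0(m_0+1)$. So $\|F_l\|_1\le C\eps^{-A}$, with $A$ depending only on $m_0$. After $m_0$ steps, \eqref{eq:eta} and \eqref{eq:fixed} give
\[
\Big|\la F_0\ra-\sum_{l<m_0}F_l(0)\Big|\le C\eta^{-1}\eps^{\delta m_0/3}+C\eps^{-A}\big(\eps^{-1}L^{-3}+\eps^{\gamma_M}\big).
\]
We choose $m_0$, then the power of $\eps_0^{-1}$ defining $L$, and then $M$, so large that all these errors are $O(\eps^{\gamma'})$. We arrive at
\begin{equation}\label{eq:poly}
\fe(\eps)=c_0(r_0a)^{-2}\Big(1-\sum_{l<m_0}F_l(0)\Big)+O(\eps^\gamma)
\end{equation}
for all $\eps$ as in \eqref{eq:window}.

By \eqref{eq:coef} and Prop.~\ref{prop:fixed}, the main term in \eqref{eq:poly} is a polynomial in $\eps$, $\eps^{-1}$ and collision integrals $I_{a/\sqrt\tau}(F)$. Its coefficients do not depend on $k$. Its degree is bounded, and the $\ell^1$ norm of its coefficients is bounded by a power of $\eps_0^{-1}$; neither the degree nor this power depends on $\eps_0$ or $k_0$. Since $a/\sqrt\tau\le\eps^{1/2}$, we can replace each collision integral by its expansion from Prop.~\ref{prop:coll}, to such a high order that the total error is $O(\eps^\gamma)$. Hence there is $J$, independent of $\eps_0$ and $k_0$, such that
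\[
\fe(\eps_0q^{-k})=\sum_{|j|\le J}\sum_{l=0}^Jb_{jl}(\eps_0)\,q^{-jk}k^l+O(\eps_0^\gamma),\qquad0\le k\le k_0.
\]
We need no information on the numbers $b_{jl}(\eps_0)$, which depend on all our auxiliary choices, because the sum is annihilated by the operator $D_J$ from \eqref{eq:DJ}. Take $k_0$ equal to the order of $D_J$. With $(T\fe)(\eps)=\fe(\eps/q)$, we have shown that
\[
|(D_J\fe)(\eps_0)|\le C\eps_0^\gamma\qquad\text{for all sufficiently small }\eps_0.
\]

The function $\fe$ is bounded and continuous. We apply \eqref{eq:crit} along each geometric sequence with ratio $1/q$. The geometric sums used to prove \eqref{eq:crit} converge uniformly in the starting point. Therefore
\begin{equation}\label{eq:periodic}
\fe(\eps)=\sum_{0\le j<\gamma}\sum_{l=0}^Jc^{(q)}_{jl}(\log\eps)\,\eps^j(\log\eps)^l+O(\eps^\gamma),
\end{equation}
where the functions $c_{jl}^{(q)}$ are continuous and periodic, with period $\log q$.

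To see that they are constant, compare \eqref{eq:periodic} for $q=2$ and $q=3$, treating the terms $\eps^j(\log\eps)^l$ in decreasing order of size. If all larger terms agree, then $c_{jl}^{(2)}(x)-c_{jl}^{(3)}(x)\to0$ as $x\to-\infty$. Since $\log2/\log3$ is irrational, for any $x',x''$ we can let $x\to-\infty$ so that $x=x'$ modulo $\log2$ and $x\to x''$ modulo $\log3$. Hence $c_{jl}^{(2)}(x')=c_{jl}^{(3)}(x'')$, and both functions are equal to the same constant.

The coefficients of an asymptotic expansion are unique, so these constants do not depend on $\gamma$. In particular, only finitely many powers of $\log\eps$ accompany each power of $\eps$. Recalling that $\eps^2=(8\pi)^3\rho\fa^3$ and $e(\rho)=8\pi\fa\rho^2\fe(\eps)$, we obtain \eqref{eq:main}. \qed

\appendix

\section{Expansion of the collision integrals}\label{app}

\begin{proof}[Proof of Prop.~\ref{prop:coll}]
Let $a=a_1q^{-k}$. We call the intervals $[l,l+1)$ \emph{slabs}. A collision integral with at least one indicator is $O(a)$, so the claim holds for $\gamma=3/4$. We assume that it holds for some $\gamma\in\frac34+\frac12\bN$, for all collision integrals, and we prove it for $\gamma+1/2$.

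We will use the following observation. Suppose that the measure has Gaussian tails in certain variables, uniformly in $a$. Examples are the increments of a path and the distance between colliding paths. Then an expansion valid for Schwartz functions extends to test functions which, with their derivatives, are only polynomially bounded in these variables. The price is a factor $k^C$ in the remainder. Indeed, to estimate $D_Jf$ at $k$, we can cut off these variables at distance $k+1$, with an error $O(e^{-ck^2})$; then we argue as for \eqref{eq:crit}. Since the remainders obtained below are $O(k^Ca^{\gamma+3/4})$, such factors are harmless. In particular, we can assume that $F$ is a Schwartz function of all positions at integer times.

\emph{Step 1: separated collisions.} Call a product of indicators \emph{separated} if it requires collisions in two non-adjacent slabs. We claim that its integral has an expansion with remainder $O(k^Ca^{\gamma+3/4})$.

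Divide each slab into $q^{2b}$ equal cells. By inclusion-exclusion, the product is a linear combination of products of indicators \eqref{eq:event} for cells. Each of these still requires a collision in both slabs. Consider a slab between the two. A term that requires collisions in all its cells is $O(a^{\gamma+1})$ if $b$ is large, as in the proof of Lemma~\ref{lm:tree}(iii). Every other term leaves one of these cells unconstrained. By the Markov property, its integral is $(I'_a\otimes I''_a)(\widetilde F)$. Here $I'_a$ and $I''_a$ are the collision integrals before and after this cell, after rescaling by $q^b$, and $\widetilde F$ is the product of $F$ with the heat kernels across the cell.

By the induction hypothesis, $I'_a$ and $I''_a$ have expansions with values in the tempered distributions, with remainders $O(a^\gamma)$. Each of them contains a collision. Hence they, and their truncated expansions, are $O(a^{3/4})$. So the tensor product has an expansion with remainder $O(a^{\gamma+3/4})$. With the observation above, the claim follows.

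\emph{Step 2: decomposition into scales.} By inclusion-exclusion, it is enough to consider the indicator of a union of events \eqref{eq:event}. Let $\cC\subset[0,m)$ be the set of times at which one of the corresponding collisions occurs. We have to expand the integral of $F\,\one_{\cC\neq\emptyset}$.

At level $r\ge0$, divide time into cells of length $q^{-2r}$. Let $\one_i$ be the indicator that the $i$-th cell meets $\cC$. Then $U_r=\sum_i\one_i(1-\one_{i+1})$ is the number of maximal runs of occupied cells. The difference $U_r-U_{r-1}$ counts the gaps that are visible at level $r$ but not at level $r-1$:
\begin{equation}\label{eq:gaps}
U_r-U_{r-1}=\sum_{i,i'}\one_i\,\one_{i'}\prod_{i<i''<i'}(1-\one_{i''}).
\end{equation}
The sum runs over $i'\ge i+2$ such that no full cell of level $r-1$ lies between the cells $i$ and $i'$. This condition depends only on $i'-i$ and on $i$ modulo $q^2$, and it implies $i'-i<2q^2$. We write
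\begin{equation}\label{eq:tele}
\one_{\cC\neq\emptyset}=U_k-\sum_{r=1}^k(U_r-U_{r-1})-(U_0-\one_{\cC\neq\emptyset}).
\end{equation}
The last term counts the gaps at level zero, and it is covered by Step 1. The same holds for any fixed number of terms with small $r$. After rescaling, every term in \eqref{eq:gaps} is a linear combination of separated products.

\emph{Step 3: a single scale.} Let $\ell=q^{-r}$. Expand a term of \eqref{eq:gaps} in products of indicators for single pairs and cells, and consider one such product. It depends only on the paths in a window $[t,t+b\ell^2]$, with $b\le2q^2$. Integrating out the paths outside the window, we replace $F$ by a Schwartz function of the positions at the two ends of the window. If the window lies in one slab, this function is obtained from $F$ by applying heat semigroups. So it is smooth in $t$ and $\ell^2$, up to the boundary of the slab. For the bounded number of windows that contain an integer time, we keep the positions at that time as additional arguments.

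The pairs occurring in the product define a graph on $\{1,\dots,n\}$, with $c<n$ components. Choose one path in each component. Write $\omega_i(t+\ell^2s)=x_i+\ell\,\widetilde\omega_i(s)$, where $x_i$ is the position at time $t$ of the path chosen in the component of $i$. This gives a Jacobian $\ell^{3(n-c)}$, and the rescaled paths collide at distance $a/\ell=a_1q^{-(k-r)}$. Integrate over the $c$ positions $x_i$. What remains is a test function of the variables $\ell\,\widetilde\omega_i(s)$, at integer times $s$, with bounded derivatives. The rescaled measure has Gaussian tails in all $\widetilde\omega_i(s)$.

Inside a slab, the times $t$ of the windows of a given type form an arithmetic progression with step $q^2\ell^2$. Its ends lie at fixed multiples of $\ell^2$ from the boundary of the slab. We apply the Euler-Maclaurin formula to the sum over $t$, and Taylor's formula in $\ell$. Since $3(n-c)-2\ge1$, we find, for every $j_0$,
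\begin{equation}\label{eq:scale}
\int F\,(U_r-U_{r-1})\,d\omega_1\cdots d\omega_n=\sum_{j=1}^{j_0-1}q^{-jr}f^{(j)}_{k-r}+q^{-j_0r}\widetilde f^{(r)}_{k-r}.
\end{equation}
Here $f^{(j)}$ and $\widetilde f^{(r)}$ are finite sums of separated integrals. Their test functions have polynomially bounded derivatives, uniformly in $r$, and those of $f^{(j)}$ do not depend on $r$. By Step 1, all these sequences have expansions with remainder $O(k^Cq^{-(\gamma+3/4)k})$, uniformly in $r$.

The same computation applies to $U_k$. In that case the rescaled distance is $a_1$, independent of $k$, and we directly get an expansion in powers of $q^{-k}$ to any order.

\emph{Step 4: the sum over scales.} The sequence $s_k=\sum_{r=1}^kq^{-jr}f^{(j)}_{k-r}$ satisfies $(T-q^{-j})s=q^{-j}f^{(j)}$. Arguing as for \eqref{eq:crit}, it has an expansion with a remainder of the same form as $f^{(j)}$. This is the step in which powers of $k$, that is, logarithms of $a$, are created. For the last term in \eqref{eq:scale}, note that shifting a sequence by $r$, and extending it by zero, increases the coefficients and the remainder of its expansion by at most a factor $Cr^Cq^{(\gamma+3/4)r}$. So the sum over $r$ converges if $j_0>\gamma+1$. Inserting these expansions in \eqref{eq:tele}, we obtain a remainder $O(k^Ca^{\gamma+3/4})$. This completes the induction.
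\end{proof}

\end{document}
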